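\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The mean field equation on the CR sphere]{Uniqueness for the mean field equation on the CR sphere and a Liouville theorem on the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
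We classify all critical points of the Beckner--Onofri functional on the CR sphere $\Sph^{2n+1}$, for every $n\geq 1$ and every parameter $\alpha\geq\frac12$. For $\alpha\neq1$ they are constant. For $\alpha=1$, which is the constant $Q'$-curvature equation, they are the optimizers found by Branson, Fontana and Morpurgo. The threshold $\frac12$ is optimal, and no symmetry or minimality is assumed. To make up for the lack of moving plane and sphere covering arguments, we show that an indefinite functional on the Hardy space becomes positive, with an explicit constant, under a center of mass condition.

As consequences we obtain a Liouville theorem on the Heisenberg group and a stability inequality for the logarithmic Hardy--Littlewood--Sobolev inequality whose best constant is explicit and is not attained.
\end{abstract}

\maketitle

\section{Introduction and main results}

An integer $n\geq1$ is fixed in all that follows, and we put $N=n+1$ and $Q=2N$. We write $\B$ for the unit ball of $\C^N$, $\Sph=\Sph^{2n+1}$ for its boundary, and $\sigma$ for the uniform probability measure on $\Sph$.

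\subsection{The Beckner--Onofri inequality on the CR sphere}

Let $\mathcal P$ be the space of real CR-pluriharmonic functions, that is, the closure in $L^2(\Sph)$ of the real parts of holomorphic polynomials. Branson, Fontana and Morpurgo \cite{BFM} introduced the operator $A'$ on $\mathcal P$ given by
\[
A' (\re Y) = j(j+1)\cdots(j+n)\,\re Y
\]
for holomorphic polynomials $Y$ which are homogeneous of degree $j$. It is the CR counterpart of the conformally invariant operator of critical order. For $\alpha>0$ let
\[
J_\alpha(u):=\frac{\alpha}{2\,N!}\int u\,A'u\,d\sigma+\int u\,d\sigma-\log\int e^u\,d\sigma .
\]
It is proved in \cite{BFM} that $J_1\geq0$ on $\mathcal P$, with equality exactly when $e^u$ is a multiple of an element of
\[
\mathcal M:=\{h_z\,:\,z\in\B\},\qquad h_z(\zeta):=\Big(\frac{1-|z|^2}{|1-\zeta\cdot\bar z|^2}\Big)^{N}.
\]
The dual statement is the logarithmic Hardy--Littlewood--Sobolev (HLS) inequality \cite{BFM,FL}. For a probability density $\mu$ on $\Sph$ it reads
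\begin{equation}\label{logHLS}
\Ent(\mu):=\int\mu\log\mu\,d\sigma\ \geq\ W(\mu):=N\iint\log\frac1{|1-\zeta\cdot\bar\eta|}\,d\mu(\zeta)\,d\mu(\eta).
\end{equation}

\subsection{The mean field equation}

The Euler--Lagrange equation of $J_\alpha$ is
\begin{equation}\label{MF}
\frac{\alpha}{N!}\,A'u=\frac{\Pi(e^u)}{\int e^u\,d\sigma}-1,
\end{equation}
where $\Pi$ is the orthogonal projection on $\mathcal P$. By a \emph{solution} we mean a function $u\in\mathcal P$ with $e^u\in L^1(\Sph)$ which satisfies \eqref{MF} when tested against pluriharmonic polynomials.

For $\alpha=1$ the equation has a geometric meaning \cite{CaYa,Hi,CHY}. If $\theta_0$ is the standard contact form, \eqref{MF} says that the pluriharmonic part of the $Q'$-curvature of $e^{u/N}\theta_0$ is constant. In particular, \eqref{MF} holds for every pseudo-Einstein contact form of constant $Q'$-curvature on the standard CR sphere.

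The Riemannian analogue of \eqref{MF} has a long history. For $\alpha=1$, the classification of solutions is due to Chen and Li \cite{ChLi} in dimension two and to Lin \cite{Lin} and Wei and Xu \cite{WX} in higher dimensions. These proofs use moving planes. The range $\frac12\leq\alpha<1$ is harder. On $\Sph^2$, Gui and Moradifam \cite{GM} proved by their sphere covering inequality that all solutions are constant, and thereby settled a conjecture of Chang and Yang \cite{ChYa}. For axially symmetric solutions in higher dimensions see \cite{GHX}.

Neither method is available for \eqref{MF}. The arguments of \cite{BFM,FL} use the second variation, and so they apply to optimizers only. The classification theorem of Jerison and Lee \cite{JL}, recently extended to arbitrary entire solutions \cite{JLi}, concerns the second order Yamabe equation. Closest to our subject is the preprint of Chen and Lu \cite{CL} on the sharp form of the inequality of \cite{BFM} under a zero-moment constraint and on its stability; see also \cite{WYY,FJWX} for constrained Sobolev inequalities on $\Sph^n$. To the best of our knowledge, the solutions of \eqref{MF} have not been classified for any $n\geq1$ and any $\alpha\in[\frac12,1]$. The purpose of this paper is to do so.

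\subsection{The center of mass condition}

Our approach is suggested by K\"onig's work \cite{Ko} on the reverse Sobolev inequality, which builds on \cite{Ha,GYZ}. The quadratic form in that problem is indefinite. It becomes positive once a conformal map has been used to remove the first moments, and in part of the parameter range this normalization even yields the best stability constant.

We apply this idea to critical points. A solution of \eqref{MF} gives a density $\mu=|G|^2$ with $G$ holomorphic. Testing the equation against the radial derivative of $\log G$ leads to the identity
\begin{equation}\label{intro identity}
\int \bar G\,RG\,d\sigma-\frac N\alpha\sum_{j\geq1}\Big|\int\zeta^{\otimes j}\,d\mu\Big|^2=0,\qquad R:=\sum_{i=1}^N z_i\partial_{z_i}.
\end{equation}
As a functional of $G$, the left side vanishes on $\mathcal M$ if $\alpha=1$ and takes both signs if $\alpha<1$. We call a density $\mu$ \emph{balanced} if
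\begin{equation}\label{balanced}
\int\zeta\,d\mu(\zeta)=0 .
\end{equation}
Our key observation is Proposition \ref{prop key}: for balanced $\mu$ and $\alpha\geq\frac12$, the left side of \eqref{intro identity} is strictly positive unless $G$ is constant.

\subsection{Main results}

\begin{theorem}\label{thm sphere}
Let $n\geq1$.
\begin{enumerate}[(a)]
\item If $\alpha\geq\frac12$ and $\alpha\neq1$, then every solution of \eqref{MF} is constant.
\item If $\alpha=1$, then the solutions of \eqref{MF} are precisely the functions $\log h_z+c$ with $z\in\B$ and $c\in\R$.
\item For every $\eps>0$ there is $\alpha\in(\frac12-\eps,\frac12)$ for which \eqref{MF} has a nonconstant solution.
\end{enumerate}
\end{theorem}

Part (b) has a counterpart on the Heisenberg group $\Hn=\C^n\times\R$. For $\xi=(x,t)$ we use the conventions
\[
\xi\xi'=(x+x',\,t+t'+2\im x\cdot\bar x'),\qquad \delta_a\xi=(ax,a^2t),\qquad|\xi|=(|x|^4+t^2)^{1/4},
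\]
and we set $d(\xi,\xi')=|\xi'^{-1}\xi|$ and $\omega(\xi)=1+|x|^2-it$. A function on $\Hn$ is called \emph{standard} if it has the form
\[
c\,\big|\omega\big(\delta_a(\xi_0^{-1}\xi)\big)\big|^{-Q}\qquad\text{with } c,a>0,\ \xi_0\in\Hn .
\]

\begin{theorem}\label{thm heisenberg}
Let $u:\Hn\to\R$ be measurable, with $\int e^u\,d\xi<\infty$ and
\begin{equation}\label{liouville}
u(\xi)=\int_{\Hn}\log\frac{1+|\xi'|}{d(\xi,\xi')}\,e^{u(\xi')}\,d\xi'+\mathrm{const}\qquad\text{for a.e. }\xi .
\end{equation}
Then $\int e^u\,d\xi=2Q$ and $e^u$ is standard.
\end{theorem}

Theorems of this kind are the starting point of blow-up analysis. We illustrate this on the Euler--Lagrange equation of the HLS inequality of Frank and Lieb \cite{FL}.

\begin{theorem}\label{thm small}
There is $\lambda_0=\lambda_0(n)>0$ with the following property. If $0<\lambda<\lambda_0$, $q=2Q/\lambda$, and $0<v\in L^q(\Hn)$ solves
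\begin{equation}\label{HLS eq}
v(\xi)=\int_{\Hn}d(\xi,\xi')^{-\lambda}\,v(\xi')^{q-1}\,d\xi',
\end{equation}
then $v^q$ is standard.
\end{theorem}

Our last result is a stability inequality in the sense of Bianchi and Egnell \cite{BE}. We measure the distance to $\mathcal M$ by relative entropy:
\[
\mathsf d(\mu):=\inf_{z\in\B}\int\mu\log\frac{\mu}{h_z}\,d\sigma .
\]

\begin{theorem}\label{thm stability}
Every probability density $\mu$ on $\Sph$ with finite entropy satisfies
\begin{equation}\label{stability}
\Ent(\mu)-W(\mu)\geq\tfrac12\,\mathsf d(\mu).
\end{equation}
The constant $\frac12$ is the best possible, and equality holds only for $\mu\in\mathcal M$. Moreover, $\Ent(\mu)\geq2W(\mu)$ if $\mu$ is balanced.
\end{theorem}

\begin{remarks}
\begin{enumerate}[(i)]
\item The restriction $n\geq1$ matters. On the circle, \eqref{MF} has nonconstant solutions for $\alpha=\frac12$, namely the optimizers of the improved Lebedev--Milin inequality \cite{OPS,Wi}.
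\item By duality, the last assertion of Theorem \ref{thm stability} gives $J_{1/2}(u)\geq0$ whenever $\int\zeta e^u\,d\sigma=0$. Such constrained inequalities are the subject of \cite{CL}, and we claim no novelty for this consequence. It bounds the value of $J_\alpha$ from below, whereas Theorem \ref{thm sphere} excludes nontrivial critical points at every level.
\item Our $\lambda_0$ is not explicit, and our method does not reach all $\lambda\in(0,Q)$. A moving plane argument for \eqref{HLS eq} in the full range is put forward in \cite{PV}. We do not rely on it.
\end{enumerate}
\end{remarks}

\subsection{Notation}

A \emph{density} is a function $0\leq\mu\in L^1(\sigma)$ with integral $1$, and $d\mu=\mu\,d\sigma$. We denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the scalar product and the norm of $L^2(\sigma)$, and by $\mathcal H^2\subset L^2(\sigma)$ the Hardy space. We put
\[
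\LL\mu(\zeta):=\int\log\frac1{|1-\zeta\cdot\bar\eta|}\,d\mu(\eta),\qquad \gamma:=\frac1\alpha .
\]
For a word $I=(i_1,\dots,i_j)\in\{1,\dots,N\}^j$ we write $|I|=j$ and $\zeta_I=\zeta_{i_1}\cdots\zeta_{i_j}$. The squared moments of $\mu$ are
\[
M_j(\mu):=\sum_{|I|=j}\Big|\int\zeta_I\,d\mu\Big|^2=\iint(\zeta\cdot\bar\eta)^j\,d\mu(\zeta)\,d\mu(\eta).
\]
Thus $\mu$ is balanced if and only if $M_1(\mu)=0$.

\section{The balance condition}

This section contains two results. The first says that \eqref{balanced} can always be achieved by an automorphism; this kind of normalization is classical, see \cite{FL,Ko}. The notation $\mu^z$ is explained in Section \ref{sec prelim}.

\begin{proposition}\label{prop gauge}
Let $\mu$ be a density with finite entropy. Then there is $z\in\B$ such that $\mu^z$ is balanced and $\mathsf d(\mu)=\Ent(\mu^z)$. The point $z$ lies in a compact subset of $\B$ which depends only on an upper bound for $\Ent(\mu)$.
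\end{proposition}

The second result shows what is gained from \eqref{balanced}.

\begin{proposition}\label{prop key}
Let $G\in C^1(\overline\B)$ be holomorphic in $\B$, and suppose that $\mu=|G|^2$ is a balanced density. Let $\tau$ be the largest eigenvalue of the matrix $\big(\int\zeta_i\bar\zeta_k\,d\mu\big)_{i,k}$. Then $\tau<1$ and
\begin{equation}\label{key}
\langle RG,G\rangle\ \geq\ N\Big(1+\frac1\tau\Big)\sum_{j\geq1}M_j(\mu).
\end{equation}
\end{proposition}

Without the balance condition the proof gives \eqref{key} with the constant $N$. In one complex variable, that inequality is known from the work of G\'erard and Lenzmann \cite{GL} and Badreddine \cite{Ba} on Calogero--Moser type equations. It is also close to Milin's proof of the Lebedev--Milin inequalities. The use of the coordinate functions as test directions is borrowed from \cite{FL}.

\subsection{Preliminaries}\label{sec prelim}

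The facts recalled here can be found in \cite[Chapters 1--3 and 5]{Ru}.

\textit{Homogeneous polynomials.} Let $d_j=\binom{j+N-1}{j}$. The monomials are orthogonal in $L^2(\sigma)$, with $\|\zeta^\beta\|^2=(N-1)!\,\beta!/(N-1+|\beta|)!$. The projection on holomorphic polynomials of degree $j$ has the kernel $d_j(\zeta\cdot\bar\eta)^j$.

Expanding the logarithm, we see that $\LL$ vanishes on constants and on $\mathcal P^\perp$. On real parts of holomorphic polynomials of degree $j\geq1$, the operator $2N\LL$ has the eigenvalue
\begin{equation}\label{eigenvalues}
\frac{N}{j\,d_j}=\frac{N!}{j(j+1)\cdots(j+n)} .
\end{equation}
Also, $\LL\mu\in\mathcal P$ for every density $\mu$. Hence $u$ solves \eqref{MF} if and only if $\mu=e^u/\int e^u\,d\sigma$ satisfies
\begin{equation}\label{MF integral}
\log\mu=2\gamma N\,\LL\mu+\mathrm{const}.
\end{equation}

\textit{Automorphisms.} For $z\in\B$ let $\varphi_z$ be the involutive automorphism of $\B$ which exchanges $0$ and $z$. Its Jacobian on $\Sph$ is $h_z$, and
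\begin{equation}\label{covariance}
|1-\varphi_z(\zeta)\cdot\overline{\varphi_z(\eta)}|=h_z(\zeta)^{1/Q}\,h_z(\eta)^{1/Q}\,|1-\zeta\cdot\bar\eta| .
\end{equation}
We define $\mu^z:=(\mu\circ\varphi_z)\,h_z$. The map $\mu\mapsto\mu^z$ is an involution on densities. It permutes $\mathcal M$, and $1^z=h_z$. From \eqref{covariance} we get
\[
2N(\LL\mu)\circ\varphi_z=2N\LL\mu^z-\log h_z-\int\log h_z\,d\mu^z .
\]
Consequently this map preserves $\Ent-W$, the distance $\mathsf d$, and equation \eqref{MF integral} with $\gamma=1$. Since $\int\zeta\,h_z\,d\sigma=z$, the only balanced element of $\mathcal M$ is $1$.

\textit{Caps.} The function $|1-\zeta\cdot\bar\eta|^{1/2}$ is a metric on $\Sph$, and
\begin{equation}\label{caps}
\sigma(\{\eta:|1-\zeta\cdot\bar\eta|<r\})\asymp r^N\qquad\text{for } 0<r\leq1 .
\end{equation}
In particular, $|1-\zeta\cdot\bar\eta|^{-s}$ is integrable in $\eta$ if and only if $s<N$. We also use that $|1-rw|\geq\frac12|1-w|$ for $|w|\leq1$ and $0\leq r\leq1$. Some elementary bounds on $\LL\mu$ are collected in Lemma \ref{lem potential}.

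\subsection{The proof of Proposition \ref{prop gauge}}

We have
\begin{equation}\label{relative entropy}
\int\mu\log\frac\mu{h_z}\,d\sigma=\Ent(\mu)+2N\int\log|1-\zeta\cdot\bar z|\,d\mu-N\log(1-|z|^2).
\end{equation}
By Lemma \ref{lem potential}(b), the middle term is at least $-2N(\Ent(\mu)+C)$. Hence \eqref{relative entropy} attains its minimum at some $z\in\B$. Comparing with the value at $0$ gives
\[
-\log(1-|z|^2)\leq2(\Ent(\mu)+C).
\]
Since $(h_z)^z=1$, the minimum for the density $\mu^z$ is attained at the origin. Thus $\mathsf d(\mu)=\Ent(\mu^z)$. The vanishing of the gradient of \eqref{relative entropy} at the origin says that $\mu^z$ is balanced. \qed

\subsection{The proof of Proposition \ref{prop key}}

Let $T_I$ be the adjoint in $\mathcal H^2$ of multiplication by $\zeta_I$. Then $T_I=T_{i_1}\cdots T_{i_j}$. The formula for $\|\zeta^\beta\|$ shows that
\begin{equation}\label{Ti}
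T_iY=\frac{\partial_{z_i}Y}{k+N-1}\qquad\text{if $Y$ is homogeneous of degree $k$.}
\end{equation}

\textit{Step 1: A sum of squares.} For such $Y$ with $k\geq1$, Euler's identity gives
\[
\sum_i\|T_iY\|^2=\sum_i\langle\zeta_iT_iY,Y\rangle=\frac{k}{k+N-1}\|Y\|^2=\frac{d_{k-1}}{d_k}\|Y\|^2 .
\]
By iteration, $\sum_{|I|=j}\|T_IY\|^2$ equals $\frac{d_{k-j}}{d_k}\|Y\|^2$ for $j\leq k$, and it vanishes for $j>k$. Moreover,
\[
N(d_0+\dots+d_{k-1})=N\binom{k+N-1}{N}=k\,d_k .
\]
Let $G=\sum_kG_k$ be the homogeneous expansion. For fixed $I$ the functions $T_IG_k$ are mutually orthogonal. Therefore
\begin{equation}\label{squares}
\langle RG,G\rangle=\sum_kk\,\|G_k\|^2=N\sum_{j\geq1}\sum_{|I|=j}\|T_IG\|^2 .
\end{equation}

\textit{Step 2: Bessel's inequality.} Both sides of \eqref{key} are invariant under $U(N)$, so we may assume that $\int\zeta_i\bar\zeta_k\,d\mu=\tau_i\delta_{ik}$. The $\tau_i$ are positive and add up to $1$. Since $N\geq2$, it follows that $\tau=\max_i\tau_i<1$.

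The balance condition says precisely that $\langle\zeta_iG,G\rangle=0$ for all $i$. Hence
\[
G,\quad\tau_1^{-1/2}\zeta_1G,\quad\dots,\quad\tau_N^{-1/2}\zeta_NG
\]
is an orthonormal system in $\mathcal H^2$. We have
\[
\langle T_IG,G\rangle=\int\bar\zeta_I\,d\mu,\qquad\langle T_IG,\zeta_iG\rangle=\int\bar\zeta_I\bar\zeta_i\,d\mu .
\]
Applying Bessel's inequality to $T_IG$ and summing over $|I|=j$, we obtain
\[
\sum_{|I|=j}\|T_IG\|^2\geq M_j(\mu)+\frac1\tau M_{j+1}(\mu).
\]
Finally, $M_1(\mu)=0$ implies $\sum_{j\geq1}M_{j+1}=\sum_{j\geq1}M_j$. Inserting this into \eqref{squares} gives \eqref{key}. \qed

\section{Uniqueness and stability on the sphere}

Theorems \ref{thm sphere} and \ref{thm stability} will be deduced from three statements. The first is a Kazdan--Warner identity.

\begin{proposition}\label{prop KW}
A bounded density which solves \eqref{MF integral} with $\gamma\neq1$ is balanced.
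\end{proposition}

\begin{proposition}\label{prop rigidity}
Let $\mu$ be a bounded, balanced density such that
\begin{equation}\label{MF multiplier}
\log\mu=2\gamma N\,\LL\mu+\re(\zeta\cdot\bar b)+c
\end{equation}
for some real $\gamma\leq2$, $b\in\C^N$ and $c\in\R$. Then $\mu=1$.
\end{proposition}

\begin{proposition}\label{prop variational}
Let $\mathcal K$ be the set of balanced densities with finite entropy, or the set of even densities with finite entropy. For $\beta>0$ and $\delta\geq0$ let
\[
\mathcal E_{\beta,\delta}(\mu):=\Ent(\mu)-\beta\,W(\mu)+\delta\,W(\mu)^2 .
\]
\begin{enumerate}[(i)]
\item If $\delta>0$, then $\mathcal E_{\beta,\delta}$ attains its infimum over $\mathcal K$.
\item Every minimizer is bounded and satisfies \eqref{MF multiplier} for some $\gamma\leq\beta$. In the even case one can take $b=0$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm sphere}]
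Let $u$ be a solution with $\alpha\geq\frac12$. Then $\mu=e^u/\int e^u\,d\sigma$ solves \eqref{MF integral} with $0<\gamma\leq2$. By Lemma \ref{lem potential}(a) we have $\mu\in L^2$. So $\LL\mu$ is bounded by Lemma \ref{lem potential}(b), and hence so is $\mu$.

If $\gamma\neq1$, then Propositions \ref{prop KW} and \ref{prop rigidity} give $\mu=1$. This is (a).

If $\gamma=1$, we choose $z$ as in Proposition \ref{prop gauge}. Then $\mu^z$ is a bounded, balanced solution of the same equation. By Proposition \ref{prop rigidity} we have $\mu^z=1$, that is, $\mu=h_z$. Conversely, $h_z=1^z$ is a solution because $1$ is. This is (b).

For (c), let $\beta>2$. By Lemma \ref{lem two caps} there is an even density at which $\mathcal E_{\beta,0}$ is negative. The same is then true for $\mathcal E_{\beta,\delta}$ with some $\delta>0$. Let $\mu$ minimize $\mathcal E_{\beta,\delta}$ among even densities. Since $\mathcal E_{\beta,\delta}(1)=0$, we have $\mu\neq1$. By Proposition \ref{prop variational}, $\mu$ solves \eqref{MF integral} with some $\gamma\leq\beta$. Even densities are balanced, so Proposition \ref{prop rigidity} forces $\gamma>2$. Since $\beta>2$ is arbitrary, (c) follows.
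\end{proof}

\begin{proof}[Proof of Theorem \ref{thm stability}]
Suppose that $\Ent<2W$ at some balanced density. Then for small $\delta>0$ the infimum of $\mathcal E_{2,\delta}$ over balanced densities is negative. By Propositions \ref{prop variational} and \ref{prop rigidity} it is attained at $\mu=1$, which is absurd. Hence $\Ent\geq2W$ on balanced densities. If equality holds at $\mu$, then $\mu$ minimizes $\mathcal E_{2,0}$, and the same two propositions give $\mu=1$.

For general $\mu$ we choose $z$ as in Proposition \ref{prop gauge} and find
\[
\Ent(\mu)-W(\mu)=\Ent(\mu^z)-W(\mu^z)\geq\tfrac12\Ent(\mu^z)=\tfrac12\,\mathsf d(\mu),
\]
with equality only if $\mu=h_z$.

To see that $\frac12$ is optimal, note that an even density satisfies
\[
\int\log|1-\zeta\cdot\bar z|^2\,d\mu=\int\log|1-(\zeta\cdot\bar z)^2|\,d\mu\geq\log(1-|z|^2).
\]
Thus $\mathsf d(\mu)=\Ent(\mu)$ by \eqref{relative entropy}. For the densities of Lemma \ref{lem two caps} we conclude that $(\Ent-W)/\mathsf d\leq\frac12+o(1)$.
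\end{proof}

\subsection{Proof of the auxiliary statements}

Let $\mu$ be a bounded density which satisfies \eqref{MF multiplier}. We define
\[
F(z):=\gamma N\int\log\frac1{1-z\cdot\bar\eta}\,d\mu(\eta)+\frac{z\cdot\bar b+c}2,\qquad G:=e^F .
\]
By Lemma \ref{lem potential}(c), $F$ and $G$ are holomorphic in $\B$ and belong to $C^1(\overline\B)$. On $\Sph$ we have $|G|^2=\mu$.

\begin{proof}[Proof of Proposition \ref{prop KW}]
Here $b=0$. From \eqref{Ti} and the homogeneous expansion of $G$ we obtain $\langle\partial_{z_i}G,G\rangle=\langle G,\zeta_i(R+N)G\rangle$. In terms of $F$, this is
\[
\int\partial_{z_i}F\,d\mu=\int\bar\zeta_i\,(\overline{RF}+N)\,d\mu .
\]
Inserting the definition of $F$ gives
\[
\gamma N\iint\frac{\bar\eta_i}{1-\zeta\cdot\bar\eta}\,d\mu\,d\mu=\gamma N\iint\frac{\bar\zeta_i}{1-\eta\cdot\bar\zeta}\,d\mu\,d\mu+(1-\gamma)N\int\bar\zeta_i\,d\mu .
\]
The double integrals converge absolutely because $N\geq2$. They coincide, as we see by exchanging $\zeta$ and $\eta$. Hence $\int\zeta_i\,d\mu=0$.
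\end{proof}

\begin{proof}[Proof of Proposition \ref{prop rigidity}]
Since $RG=G\,RF$ and $\mu$ is balanced, Lemma \ref{lem potential}(c) gives
\[
\langle RG,G\rangle=\int RF\,d\mu=\gamma N\sum_{j\geq1}M_j(\mu).
\]
On the other hand, \eqref{key} holds with $1+\frac1\tau>2\geq\gamma$. Therefore $\sum_jM_j(\mu)=0$. It follows that $\sum_kk\|G_k\|^2=\langle RG,G\rangle=0$, so $G$ is constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop variational}]
(i) The function $-\beta W+\delta W^2$ is bounded below, so a minimizing sequence has bounded entropy. A subsequence converges weakly in $L^1$. The entropy is weakly lower semicontinuous, the constraints pass to the limit, and $W$ converges by Lemma \ref{lem potential}(d).

(ii) Let $\mu$ be a minimizer. Put $\gamma=\beta-2\delta W(\mu)$ and $V=2\gamma N\LL\mu$. The function $V$ is bounded by Lemma \ref{lem potential}(b). For $\nu\in\mathcal K$ we compare $\mu$ with $(1-s)\mu+s\nu$, use the convexity of the entropy, and let $s\to0$. This gives
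\begin{equation}\label{linearized}
\Ent(\nu)-\int V\,d\nu\geq\Ent(\mu)-\int V\,d\mu .
\end{equation}
Choose $b$ to minimize the coercive function $b\mapsto\int e^{V+\re(\zeta\cdot\bar b)}\,d\sigma$. In the even case $V$ is even, and we take $b=0$. Then $\nu_*=e^{V+\re(\zeta\cdot\bar b)+c}$ belongs to $\mathcal K$ for a suitable $c$. For every $\nu\in\mathcal K$,
\[
\Ent(\nu)-\int V\,d\nu=\int\nu\log\frac\nu{\nu_*}\,d\sigma+c .
\]
Taking $\nu=\nu_*$ in \eqref{linearized} yields $\int\mu\log(\mu/\nu_*)\,d\sigma\leq0$, so $\mu=\nu_*$. In particular $\mu$ is bounded. By Lemma \ref{lem potential}(c) we have $W(\mu)\geq0$, and hence $\gamma\leq\beta$.
\end{proof}

\section{Classification on the Heisenberg group}

\subsection{Preliminaries}

\textit{The Cayley transform.} The map $\mathcal C(\xi)=\big(2x/\omega(\xi),\,2/\omega(\xi)-1\big)$ identifies $\Hn$ with $\Sph$ minus a point. It pulls $\sigma$ back to a multiple of $|\omega|^{-Q}d\xi$. For $\zeta=\mathcal C(\xi)$ and $\eta=\mathcal C(\xi')$,
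\begin{equation}\label{cayley}
|1-\zeta\cdot\bar\eta|=\frac{2\,d(\xi,\xi')^2}{|\omega(\xi)|\,|\omega(\xi')|},\qquad|1+\zeta_N|=\frac2{|\omega(\xi)|} .
\end{equation}
Under $\mathcal C$, the multiples of the measures $h_z\,d\sigma$ correspond to the measures with standard densities; see \cite{BFM,FL}. Note that $|\omega(\xi)|\asymp(1+|\xi|)^2$ and that $d$ is a metric.

\textit{Dilations.} Let $Z$ be the vector field generating $\delta_a$. Its divergence is $Q$. We write $Z_\xi$ when it acts in the variable $\xi$. In the left-invariant frame, the horizontal coefficients of $Z$ are the real coordinates of $x$ and the vertical coefficient is $2t$. The horizontal derivatives of $d$ are bounded, and $|\partial_td|\leq C/d$. Together with the homogeneity of $d$, this gives
\begin{equation}\label{Z bounds}
|Z_\xi\log d|\leq C\Big(\frac{|\xi|}d+\frac{|\xi|^2}{d^2}\Big),\qquad Z_\xi\log d+Z_{\xi'}\log d=1 .
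\end{equation}
Since $Q\geq4$, the kernel $d^{-2-\lambda}$ is locally integrable for $0\leq\lambda<2$. The potentials below have bounded densities with power decay. They are therefore $C^1$ and may be differentiated under the integral sign.

\subsection{The proof of Theorem \ref{thm heisenberg}}

Let $\Lambda=\int e^u\,d\xi$, and let $\mu\,d\sigma$ be the image of $\Lambda^{-1}e^u\,d\xi$ under $\mathcal C$. By \eqref{cayley}, equation \eqref{liouville} becomes
\begin{equation}\label{transplanted}
\mu=c\,|1+\zeta_N|^{\frac\Lambda2-Q}\,e^{\frac\Lambda2\LL\mu}
\end{equation}
for some $c>0$. Since $\LL\mu\geq-\log2$, the factor $|1+\zeta_N|^{\Lambda/2-Q}$ is integrable. By \eqref{caps} this means $\Lambda>Q$, and the factor lies in $L^p$ for some $p>1$.

Lemma \ref{lem potential}(a) and H\"older's inequality now show that $\mu\in L^r$ for some $r>1$. So $\LL\mu$ is bounded, and
\[
e^{u(\xi)}\asymp(1+|\xi|)^{-\Lambda}.
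\]
We claim that $\int|Z_\xi\log d|\,e^{u(\xi')}\,d\xi'$ is bounded uniformly in $\xi$. Indeed, by \eqref{Z bounds} the region $d\geq|\xi|/2$ contributes at most $C\Lambda$, and its complement at most $C|\xi|^Q(1+|\xi|)^{-\Lambda}$. In particular $Zu$ is bounded.

We integrate the divergence of $e^uZ$ against a cutoff function and let the cutoff radius tend to infinity. Symmetrizing with \eqref{Z bounds}, we find
\[
0=Q\Lambda+\int e^uZu\,d\xi=Q\Lambda-\iint Z_\xi\log d\ e^{u(\xi)}e^{u(\xi')}\,d\xi\,d\xi'=Q\Lambda-\frac{\Lambda^2}2 .
\]
Thus $\Lambda=2Q$, and \eqref{transplanted} is \eqref{MF integral} with $\gamma=1$. Theorem \ref{thm sphere}(b) completes the proof. \qed

\subsection{The proof of Theorem \ref{thm small}}

We use the familiar combination of blow-up and a localized Pohozaev identity. Suppose that there are solutions $v=v_k$ with $\lambda=\lambda_k\to0$ such that $v^q$ is not standard. We mostly drop the index $k$ and pass to subsequences freely. Put $f=v^{q-1}$.

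\textit{Step 1: Regularity and normalization.} Define $w$ on $\Sph$ by $v=|\omega|^{-\lambda/2}\,w\circ\mathcal C$. By \eqref{cayley}, $w\in L^q(\Sph)$ solves
\begin{equation}\label{sphere HLS}
w=c\,K(w^{q-1}),\qquad Kg(\zeta):=\int|1-\zeta\cdot\bar\eta|^{-\lambda/2}g(\eta)\,d\sigma(\eta).
\end{equation}
The operator $K$ is bounded from $L^s$ to $L^r$ whenever $1<s<r<\infty$ and $\frac1s=\frac1r+\frac{q-2}q$; see \cite{FS}. Let $V=w^{q-2}\mathbf 1_{\{w>m\}}$. For large $m$, the norm of $V$ in $L^{q/(q-2)}$ is small. Then $g\mapsto cK(Vg)$ is a contraction on both $L^q$ and $L^{2q}$. Since $w-cK(Vw)$ is bounded, it follows that $w\in L^{2q}$. By \eqref{sphere HLS} and the Cauchy--Schwarz inequality, $w$ is continuous and positive.

Hence $v$ tends to zero at infinity. After a translation and a rescaling $v\mapsto a^{\lambda/2}v\circ\delta_a$, we may assume that $v\leq v(0)=1$. Then $f\leq1$, and $d\nu:=|\xi'|^{-\lambda}f(\xi')\,d\xi'$ is a probability measure.

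\textit{Step 2: The limit.} Write
\[
q\,(v(\xi)-1)=\int q\,\big(d^{-\lambda}-|\xi'|^{-\lambda}\big)f(\xi')\,d\xi' .
\]
Let $|\xi|\leq r$ and $m\geq2r$. Since $q\lambda=2Q$ and $\nu$ has mass one, the region $|\xi'|\geq m$ contributes at most $Cr/m$. On $\{|\xi'|\leq m\}$ the kernel converges in $L^1$ to $2Q\log(|\xi'|/d)$, uniformly in $\xi$.

Let $f_\infty$ be a weak-$*$ limit of $f_k$. Then $\int f_\infty\leq1$, and locally uniformly
\[
q\,(v-1)\to U:=2Q\int\log\frac{|\xi'|}d\,f_\infty(\xi')\,d\xi' .
\]
So $f$ and $v^q$ converge locally uniformly to $e^U$, and $f_\infty=e^U$. The function $U+\log(2Q)$ solves \eqref{liouville}. By Theorem \ref{thm heisenberg}, $e^U$ is standard.

\textit{Step 3: Uniform decay.} Fix $C_0$ such that $2e^U\leq C_0(1+|\xi|)^{-3Q/2}$. Below, constants depend only on $n$, $U$ and $C_0$. We claim that there is $C_1$ such that, for all large $k$ and all large $\rho$,
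\begin{equation}\label{bootstrap}
v^q\leq C_0(1+|\xi|)^{-3Q/2}\ \text{ on }\{|\xi|\leq\rho\}\quad\Longrightarrow\quad v^q\leq C_1\rho^{-2Q}\ \text{ on }\{|\xi|=\rho\}.
\end{equation}
Assume the hypothesis. Then $f\leq C(1+|\xi|)^{-5Q/4}$ for $|\xi|\leq\rho$. Let $\chi=\chi_0(|\xi|/\rho)$ be a cutoff function with $0\leq\chi\leq1$, equal to $1$ for $|\xi|\leq\rho/8$ and to $0$ for $|\xi|\geq\rho/4$. Put
\[
d\pi=d(\xi,\xi')^{-\lambda}f(\xi)f(\xi')\,d\xi\,d\xi',\qquad\Omega=Z_\xi\log d-\tfrac12 .
\]
The measure $\pi$ is symmetric with marginal $v^q\,d\xi$, and $\Omega$ is antisymmetric by \eqref{Z bounds}. Integrating the divergence of $\chi v^qZ$ and using \eqref{HLS eq}, we get
\begin{equation}\label{pohozaev}
\int(Z\chi)\,v^q\,d\xi=2Q\iint\chi(\xi)\,\Omega\,d\pi=2Q\iint\big(\chi(\xi)-\chi(\xi')\big)_+\Omega\,d\pi .
\end{equation}
The left side is $O(\rho^{-Q/2})$. On the right side only pairs with $|\xi|\leq\rho/4$ and $|\xi'|\geq\rho/8$ contribute. By \eqref{Z bounds} we can fix $\eps\in(0,\frac1{16})$ such that $\Omega\leq-\frac14$ for those pairs with $|\xi|\leq\eps\rho$.

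The pairs with $|\xi|\geq\eps\rho$ contribute $O(\rho^{-Q/2})$. Indeed, where $d\geq\rho/4$, the kernel $\Omega$ is bounded and the marginal of $\pi$ is $v^q$. Where $d<\rho/4$, we have $f(\xi)f(\xi')\leq C\rho^{-5Q/2}$ and $|\Omega|\leq C\rho^2/d^2$.

Consequently $\pi(\{|\xi|\leq1,\ |\xi'|\geq\rho/4\})\leq C\rho^{-Q/2}$. On this set $d\leq2|\xi'|$, and $\int_{|\xi|\leq1}f$ is bounded below by Step 2. Therefore
\begin{equation}\label{tail}
\nu(\{|\xi'|\geq\rho/4\})\leq C\rho^{-Q/2}.
\end{equation}
Now let $|\xi|=\rho$ and $a=\rho|\xi'|/d$. Then
\[
\rho^\lambda v(\xi)=\int a^\lambda\,d\nu\leq1+\lambda\int a^\lambda\log_+a\,d\nu .
\]
We show that the last integral is bounded. For $|\xi'|<\rho/4$ we have $a\leq\frac43|\xi'|$, so this region contributes at most
\[
C\int_{|\xi'|\leq\rho}\log(2+|\xi'|)\,f\,d\xi'\leq C .
\]
For $|\xi'|\geq\rho/4$ we have $d\nu\leq d\xi'$ and
\[
a^\lambda\log_+a\leq Ca^{1/4}\leq C\rho^{1/2}\max\{1,d^{-1/4}\}.
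\]
By \eqref{tail} and the Cauchy--Schwarz inequality, this region contributes at most $C\rho^{1/2-Q/4}\leq C$. Hence $v(\xi)^q\leq(1+C\lambda)^{2Q/\lambda}\rho^{-2Q}$, which proves \eqref{bootstrap}.

By Step 2, the hypothesis of \eqref{bootstrap} holds on any fixed ball once $k$ is large. For large $\rho$ the conclusion is strictly stronger than the hypothesis on $\{|\xi|=\rho\}$. By continuity, the hypothesis therefore holds for all $\rho$. We conclude that $v^q\leq C(1+|\xi|)^{-2Q}$ on $\Hn$ for all large $k$.

\textit{Step 4: Local uniqueness.} By Steps 2 and 3, the densities $\mu=w^q/\int w^q\,d\sigma$ are uniformly bounded and converge in $L^1$ to an element of $\mathcal M$. By \eqref{covariance}, equation \eqref{sphere HLS} is invariant under $\mu\mapsto\mu^z$, up to the value of $c$. Using Proposition \ref{prop gauge}, including its compactness assertion, we may thus also assume that $\mu$ is balanced. The limit is then equal to $1$.

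Write $w^{q-1}/\int w^{q-1}\,d\sigma=1+\phi$. Then $\int\phi\,d\sigma=0$ and $\|\phi\|\to0$. Let $\psi=(q-1)K\phi/K1$, where $K1$ is a constant. Since $q\lambda/2=2N$,
\[
(q-1)\Big(\frac{|1-\zeta\cdot\bar\eta|^{-\lambda/2}}{K1}-1\Big)\longrightarrow2N\log\frac1{|1-\zeta\cdot\bar\eta|}\qquad\text{in }L^2(d\sigma(\eta)).
\]
Thus $\psi=2N\LL\phi+o(\|\phi\|)$ uniformly on $\Sph$. In particular $\|\psi\|_\infty\leq C\|\phi\|$.

Equation \eqref{sphere HLS} says that $1+\phi$ is proportional to $(1+\frac\psi{q-1})^{q-1}$. Both $\phi$ and $\psi$ have mean zero, so $\phi=\psi+O(\|\phi\|^2)$ uniformly. Since $\mu$ is proportional to $(1+\phi)^{q/(q-1)}$ and balanced, we have $\int\zeta\,\phi\,d\sigma=O(\|\phi\|^2)$.

By \eqref{eigenvalues}, the norm of $2N\LL$ on the orthogonal complement of the linear functions is $\frac1{N+1}\leq\frac13$. Therefore $\|\phi\|\leq(\frac13+o(1))\|\phi\|$. So $\phi=0$ for large $k$, and $v_k^q$ is standard. This contradiction proves the theorem. \qed

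\appendix

\section{Some computations}

Part (a) of the next lemma is the argument of Brezis and Merle \cite{BM}.

\begin{lemma}\label{lem potential}
Let $\mu$ be a density.
\begin{enumerate}[(a)]
\item We have $\LL\mu\geq-\log2$, and $e^{p\LL\mu}\in L^1$ for every $p>0$.
\item We have $\LL\mu\leq\Ent(\mu)+C$, where $C$ depends only on $n$.
\item If $\mu$ is bounded, then $F_\mu(z)=\int\log\frac1{1-z\cdot\bar\eta}\,d\mu(\eta)$ is holomorphic in $\B$ and belongs to $C^1(\overline\B)$. Moreover,
\[
\int RF_\mu\,d\mu=\sum_{j\geq1}M_j(\mu)<\infty,\qquad W(\mu)=N\sum_{j\geq1}\frac{M_j(\mu)}j .
\]
\item The functional $W$ is continuous along weakly $L^1$-convergent sequences of densities with bounded entropy.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The lower bound follows from $|1-\zeta\cdot\bar\eta|\leq2$. For bounded $\mu$ the potential is bounded. Otherwise, write $\mu=\mu_1+\mu_2$ with $\mu_1,\mu_2\geq0$, where $\mu_2$ is bounded and $0<m:=\int\mu_1\,d\sigma<N/p$. By Jensen's inequality,
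\[
e^{p\LL\mu_1(\zeta)}\leq\frac1m\int|1-\zeta\cdot\bar\eta|^{-pm}\,d\mu_1(\eta),
\]
and the right side is integrable by \eqref{caps}.

(b) Apply $\int g\,d\mu\leq\Ent(\mu)+\log\int e^g\,d\sigma$ to $g=-\log|1-\zeta\cdot\bar\eta|$. Here $e^g$ is integrable because $N\geq2$.

(c) The functions $\eta\mapsto(1-z\cdot\bar\eta)^{-1}$ are bounded in $L^{3/2}$, uniformly in $z\in\overline\B$. By Vitali's theorem they depend continuously on $z\in\overline\B$ as elements of $L^1$. Hence $F_\mu\in C^1(\overline\B)$. For $r<1$, power series expansion gives
\[
\int (RF_\mu)(r\zeta)\,d\mu=\sum_{j\geq1}r^jM_j,\qquad\int F_\mu(r\zeta)\,d\mu=\sum_{j\geq1}\frac{r^j}jM_j .
\]
We let $r\to1$ and use that $M_j\geq0$.

(d) Let $\ell=-\log|1-\zeta\cdot\bar\eta|$ and $m>0$. The kernel $\min\{\ell,m\}$ is continuous, so its energy is weakly sequentially continuous. If $\Ent(\mu)\leq A$ and $s>1$, then $\int_{\{\mu>s\}}d\mu\leq(A+1)/\log s$. Splitting one factor $\mu$ at height $s$ and using (b), we obtain
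\[
\iint(\ell-m)_+\,d\mu\,d\mu\leq s\int(\ell-m)_+\,d\sigma(\eta)+\frac{(A+1)(A+C)}{\log s} .
\]
Choosing first $s$ and then $m$ large makes this small, uniformly in $\mu$.
\end{proof}

\begin{lemma}\label{lem two caps}
Let $E_r=\{\zeta\in\Sph:|1-\zeta_1|<r\}$, and let $\mu_r$ be the normalized indicator function of $E_r\cup(-E_r)$. As $r\to0$,
\[
\Ent(\mu_r)=N\log\tfrac1r+O(1),\qquad W(\mu_r)\geq\tfrac N2\log\tfrac1r-O(1).
\]
\end{lemma}

\begin{proof}
The first statement follows from \eqref{caps}. Pairs of points in the same cap have $\mu_r\otimes\mu_r$-measure $\frac12$ and satisfy $|1-\zeta\cdot\bar\eta|\leq4r$. All other pairs satisfy $|1-\zeta\cdot\bar\eta|\leq2$.
\end{proof}

\end{document}
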